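\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}_2}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title[The Boltzmann equation with finite energy data]
{Stability and uniqueness for the spatially homogeneous Boltzmann equation without cutoff for all finite energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spatially homogeneous Boltzmann equation with hard potentials has exactly one weak solution whose energy does not exceed the initial one, for every initial probability measure with finite energy. The angular kernel only needs a finite momentum transfer, and the kinetic exponent is any $\gamma>0$. The flow is Lipschitz for a distance which metrizes quadratic Wasserstein convergence, with constants that depend on the data only through their energy. We also prove uniqueness for all finite energy measures for moderately soft potentials with a moderate angular singularity. In dimension $3$ this covers every inverse-power potential of exponent larger than $2$, with no assumption of regularity, entropy or higher moments.
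\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann equation}

The velocity distribution $f_t$ of a spatially uniform dilute gas in dimension $N\ge2$ solves
\begin{equation}\label{BE}
\partial_t f(v)=\int_{\R^N\times\mathbb S^{N-1}}B\,\big[f(v')f(v'_*)-f(v)f(v_*)\big]\,dv_*\,d\sigma ,
\end{equation}
where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\,\sigma .
\]
The kernel $B$ depends on $|v-v_*|$ and on the angle $\theta\in[0,\pi]$ between $\sigma$ and $v-v_*$. Mass, momentum and energy are formally conserved. We ask whether finiteness of these quantities is enough for the Cauchy problem to be well posed.

\subsection{Assumptions on the collision kernel}

We always assume
\begin{itemize}
\item[{\bf H1.}] $B=|v-v_*|^\gamma\,b(\cos\theta)$, where $b\ge0$ is measurable and
\[ 0<\int_{\mathbb S^{N-1}}b(\cos\theta)\sin^2\theta\,d\sigma<\infty . \]
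\end{itemize}
We add one of the following conditions.
\begin{itemize}
\item[{\bf H2-1.}] (Hard potentials.) $\gamma>0$.
\item[{\bf H2-2.}] (Moderately soft potentials.) For some $\nu\in(0,1)$ one has $-\nu<\gamma\le0$, and $\theta^{N-1+\nu}\,b(\cos\theta)$ is bounded above on $(0,\pi]$ and bounded below by a positive constant near $\theta=0$.
\end{itemize}
Under {\bf H2-1}, the function $b$ may be integrable, or behave like $\theta^{-(N-1)-\nu}$ with any $\nu<2$, or have no regular behavior at all. In dimension $3$, the potential $r^{-\mu}$ gives $\gamma=1-4/\mu$ and $\nu=2/\mu$. Thus {\bf H2-1} includes hard spheres and $\mu>4$, and {\bf H2-2} includes $2<\mu\le4$.

\subsection{Goals, existing results and difficulties}

For hard potentials with angular cutoff the theory goes back to Arkeryd \cite{Ark}. Mischler and Wennberg \cite{MW} proved uniqueness for densities with finite mass and energy, and Lu and Mouhot \cite{LM} extended it to measures, for $0<\gamma\le2$. Without cutoff, uniqueness for all finite energy data is known when $\gamma=0$, by the work of Tanaka \cite{Tan} and of Toscani and Villani \cite{TV}.

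For hard potentials without cutoff, the first uniqueness theorem is due to Desvillettes and Mouhot \cite{DM}. It requires $\nu<1$ and data in a weighted $W^{1,1}$ space. Still for $\nu<1$, Fournier and Mouhot \cite{FM} replaced regularity by an exponential moment. Heydecker \cite{Hey} replaced the latter by a polynomial moment of sufficiently large order, under a convexity condition on the angular kernel. Strong singularities were treated by He \cite{He} for data in weighted Sobolev spaces. For general finite energy measures, existence was proved in \cite{LM}, under a logarithmic strengthening of {\bf H1}; see also \cite{MWY}. For the related Landau equation, Fournier and Heydecker \cite{FH} need a moment of order larger than $2$.

For moderately soft potentials, the uniqueness theorems of Fournier and Gu\'erin \cite{FG}, Fournier and Mouhot \cite{FM} and Xu \cite{Xu} require a density with finite entropy and, in part of the range, additional moments; see also \cite{soft}. For recent progress on very soft potentials we refer to \cite{ISV,DGJ}.

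Our goal is to remove all these conditions on the data. As far as we know, uniqueness at finite energy was not known without cutoff for any $\gamma\neq0$.

For hard potentials the difficulty is that energy is critical. Stability estimates naturally involve the moment of order $2+\gamma$, which need not be integrable at $t=0$. We work with test functions and estimate two quantities for the adjoint of the linearized operator. The first is $\sup|\ph|/\jb v^2$, which we control by a barrier. The second is $\|\nabla\Delta\ph\|_{L^p}$. For a suitable $p$ it scales slightly above the energy, so that collisions damp it, and it tolerates the singularity of $|v-v_*|^\gamma$ at $v=v_*$. For soft potentials, we bound the Riesz potential of an arbitrary weak solution by a maximum principle.

Several ingredients come from earlier work. Absorbing grazing collisions into a Povzner-type gain from large angles is an idea of \cite{DM}, and Povzner gains are also central in \cite{Hey,FH}. Norris \cite{Nor} used the dual linearized flow for hard spheres. The commutation of spherical means with the Laplacian is a form of Bobylev's identity \cite{Bob}. Concave truncations of the energy are used in \cite{Lu,MW}. The nonlinear maximum principle is adapted from Constantin and Vicol \cite{CV} and from Silvestre \cite{Sil}, who applies it to $f$ itself.

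\subsection{Notation}

We write $\jb v=(1+|v|^2)^{1/2}$, and $B_R$ for the ball of radius $R$ centered at $0$. Let $\cP$ be the set of probability measures on $\R^N$ with finite second moment. Convergence in $\cP$ means narrow convergence together with convergence of the second moments. We denote by $\cW_1$ the distance dual to the Lipschitz seminorm.

Put $z=v-v_*$, $\alpha=\frac12\min\{\theta,\pi-\theta\}\in(0,\pi/4]$, $c=\cos\alpha$ and $s=\sin\alpha$. Let $\beta(d\alpha)$ be the image of $b\,d\sigma$, so that {\bf H1} reads $0<\int s^2d\beta<\infty$. Up to exchanging $v'$ and $v'_*$,
\begin{equation}\label{coll}
v'=v-s^2z+sc\,|z|\,\omega,\qquad v'_*=v_*+s^2z-sc\,|z|\,\omega ,
\end{equation}
where $\omega$ is a unit vector orthogonal to $z$. We denote the uniform average in $\omega$ by $\E$ and set
\[
A_\alpha\ph(v,v_*)=\E\big[\ph(v')+\ph(v'_*)\big]-\ph(v)-\ph(v_*).
\]
This is symmetric in $(v,v_*)$, and vanishes for $\ph=1,v,|v|^2$. Since $|v'-v|=s|z|$ and $\E\omega=0$, Taylor's formula gives
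\begin{equation}\label{tay}
|A_\alpha\ph|\le 2s|z|\sup|\nabla\ph|,\qquad |A_\alpha\ph|\le2s^2|z|^2\sup|\nabla^2\ph| ,
\end{equation}
the suprema being over the ball with diameter $[v,v_*]$. Let
\[ \Theta(r)=\int\min\{1,s^2r^2\}\,d\beta . \]

A \emph{weak solution} is a narrowly continuous map $t\in[0,\infty)\mapsto f_t\in\cP$ such that, for all $0<\tau<t$:
\begin{itemize}
\item[(i)] $\int|v|^2df_t\le\int|v|^2df_0$;
\item[(ii)] $\int_\tau^t\int\jb v^\gamma\,\Theta(|v|)\,df_u\,du<\infty$;
\item[(iii)] for every $\ph\in C^2_c(\R^N)$,
\begin{equation}\label{weak}
\int\ph\,d(f_t-f_\tau)=\frac12\int_\tau^t\!\!\iint|z|^\gamma\Big(\int A_\alpha\ph\,d\beta\Big)\,df_u(v)\,df_u(v_*)\,du .
\end{equation}
\end{itemize}
The integrand is taken to be $0$ when $z=0$. Condition (ii) serves only to make \eqref{weak} absolutely convergent, since $\int|A_\alpha\ph|\,d\beta\le C\,\Theta(|z|)$ and $\Theta(2r)\le4\Theta(r)$. It follows from (i) if $\gamma\le0$, or if $\gamma\le2$ and $\int s^{2-\gamma}d\beta<\infty$. In particular it is automatic for the physical kernels above.

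When $\gamma>0$ we fix $p=N+\gamma+\min\{\gamma,1\}$ and $q=1-N/p$. Then
\begin{equation}\label{pq}
p>N+\gamma,\qquad 0<q<\min\{\gamma,1\},\qquad pq\le\gamma+1 .
\end{equation}
Let $X$ be the space of $\ph\in W^{3,p}_{\rm loc}(\R^N)$ for which
\[ \|\ph\|_X=\sup_v\,\jb v^{-2}|\ph(v)|+\|\nabla^3\ph\|_{L^p} \]
is finite, and set
\[
d(f,g)=\sup\Big\{\int\ph\,d(f-g)\ :\ \|\ph\|_X\le1\Big\}\le\int\jb v^2\,d|f-g| .
\]
The distance $d$ metrizes convergence in $\cP$. Indeed $X$ contains $C^\infty_c$ and $|v|^2$. Conversely, by Sobolev embedding, the functions $\ph/\jb v^2$ with $\|\ph\|_X\le1$ are uniformly bounded and locally equicontinuous.

When $\gamma\le0$ we set $J(f)=\sup_{w}\int|v-w|^\gamma\,df(v)$.

\subsection{Statement of the results}

Our main estimate concerns hard potentials.

\begin{theorem}\label{th:stab}
Assume {\bf H1} and {\bf H2-1}. Let $f,g$ be weak solutions with $\int\jb v^2df_0\le E$ and $\int\jb v^2dg_0\le E$. Then
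\[
\forall\,t\ge0,\qquad d(f_t,g_t)\le C\,e^{Ct}\,d(f_0,g_0),
\]
where $C$ depends only on $N$, $\gamma$, $b$ and $E$.
\end{theorem}

For soft potentials we have the following statement. Its first part is essentially an estimate of \cite{FM}, and the new point is \eqref{Jbound}.

\begin{proposition}\label{pr:soft}
Assume {\bf H1} and {\bf H2-2}, and let $f,g$ be weak solutions. Then, with $C=3\int s\,d\beta$,
\begin{equation}\label{W1}
\cW_1(f_t,g_t)\le\cW_1(f_0,g_0)\,\exp\Big(C\int_0^t\big[J(f_u)+J(g_u)\big]\,du\Big)
\end{equation}
whenever the integral is finite. If $f_0$ is not a Dirac mass, then for every $T>0$ there is $C_{f,T}<\infty$ such that
\begin{equation}\label{Jbound}
\forall\,t\in(0,T],\qquad J(f_t)\le C_{f,T}\,t^{-|\gamma|/\nu}.
\end{equation}
\end{proposition}

Together these estimates settle the Cauchy problem.

\begin{theorem}\label{th:cauchy}
Assume {\bf H1} and either {\bf H2-1} or {\bf H2-2}. For every $f_0\in\cP$, equation \eqref{BE} has a unique weak solution starting from $f_0$. It conserves momentum and energy, and satisfies \eqref{weak} also for $\tau=0$. For each $t$, the map $f_0\mapsto f_t$ is continuous on $\cP$.
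\end{theorem}

\begin{remark}\rm
For hard potentials, condition (i) cannot be dropped, because there are solutions with increasing energy \cite{Wen,LW}. The integrability in {\bf H1} is the usual condition for \eqref{weak} to make sense. For soft potentials our result is less complete: we do not treat $\gamma\le-\nu$, nor $\gamma<0$ with $\nu\ge1$. Our constants are not uniform in the grazing collision limit, and we claim nothing for the Landau equation.
\end{remark}

\subsection{Plan of the paper}

Section~\ref{sec:stab} proves Theorem~\ref{th:stab} and \eqref{W1}, taking one moment estimate (Proposition~\ref{pr:mom}) for granted. Section~\ref{sec:apriori} proves that estimate and \eqref{Jbound}, and then Theorem~\ref{th:cauchy}.

\section{Proof of the stability estimates}\label{sec:stab}

\subsection{Duality and spherical means}

Let $f,g$ be weak solutions, $D=f-g$ and $S_t=(f_t+g_t)/2$. By symmetry, any $\ph$ for which \eqref{weak} holds satisfies
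\begin{equation}\label{diff}
\int\ph\,d(D_{t'}-D_t)=\int_t^{t'}\!\!\iint|z|^\gamma\Big(\int A_\alpha\ph\,d\beta\Big)\,dD_u(v)\,dS_u(v_*)\,du .
\end{equation}
We truncate the kernel by setting $\beta_n=\mathbf 1_{\alpha\ge1/n}\,\beta$ and
\[
\Phi_n(z)=\Big(\frac{|z|}{1+|z|/n}\Big)^\gamma\ \text{ if }\gamma>0,\qquad
\Phi_n(z)=\Big(|z|+\frac1n\Big)^\gamma\ \text{ if }\gamma\le0 .
\]
The functions $\Phi_n$ are bounded and increase to $|z|^\gamma$. For $S\in\cP$, define
\[
L^n_S\ph(v)=\iint\big[\Phi_n(v-v_*)A_\alpha\ph(v,v_*)-\Phi_n(v_*)A_\alpha\ph(0,v_*)\big]\,d\beta_n\,dS(v_*).
\]
The subtracted term is constant in $v$, so it vanishes when integrated against $D_u$. Constants written $C_n$ or $h_n$ may depend on $n$; the others do not.

\begin{lemma}\label{lem:iter}
Let $\cN$ be a seminorm on test functions, $\cN^*$ the dual norm, and $0<\tau<T$. Suppose that $t\mapsto D_t$ is continuous for $\cN^*$ on $[\tau,T]$. Suppose also that the following holds for $n$ large, $h\le h_n$, $[t,t+h]\subset[\tau,T]$ and $\cN(\ph)\le1$, with $\bar S=h^{-1}\int_t^{t+h}S_u\,du$:
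\begin{gather}
\Big|\int\ph\,d(D_{t+h}-D_t)-\int_t^{t+h}\!\!\int L^n_{S_u}\ph\,dD_u\,du\Big|\le\int_t^{t+h}e_n(u)\,du,\label{ita}\\
\cN(L^n_{S_t}\ph)\le C_n,\qquad\cN(\ph+hL^n_{\bar S}\ph)\le1+\int_t^{t+h}\Lambda(u)\,du+C_nh^2 .\label{itb}
\end{gather}
Here $\Lambda\ge0$ is integrable and $\int_\tau^Te_n\to0$. Then $\cN^*(D_T)\le\cN^*(D_\tau)\exp\int_\tau^T\Lambda$.
\end{lemma}

\begin{proof}
Since $L^n_S$ is linear in $S$, \eqref{ita} bounds $\int\ph\,dD_{t+h}$ by
\[
\int(\ph+hL^n_{\bar S}\ph)\,dD_t+\int_t^{t+h}\!\!\int L^n_{S_u}\ph\,d(D_u-D_t)\,du+\int_t^{t+h}e_n .
\]
For fixed $n$ the middle term is $o(h)$, uniformly in $t$ and $\ph$. Hence
\[
\cN^*(D_{t+h})\le\Big(1+\int_t^{t+h}\Lambda+C_nh^2\Big)\,\cN^*(D_t)+o(h)+\int_t^{t+h}e_n .
\]
Iterate from $\tau$ to $T$, let $h\to0$, and then let $n\to\infty$.
\end{proof}

We now describe $A_\alpha$ at fixed $v_*$. Let $\alpha\in[0,\pi/2]$, $z\ne0$, $\hat z=z/|z|$, and let $\omega\perp z$ be a unit vector. Denote by $U$ the rotation of angle $\alpha$ in the plane $(\hat z,\omega)$, so that $Uz=\cos\alpha\,z+\sin\alpha\,|z|\,\omega$. Let $Z$ be equal to $U$ on this plane, and to $\cos\alpha\,{\rm Id}$ on its orthogonal complement. Then $|Z|\le1$ and $|Z-U|\le1-\cos\alpha$. For a function $F$ and a vector field $Y$, set
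\[
M_\alpha F(z)=\E\,F(Uz),\qquad \vec M_\alpha Y(z)=\E\,Z^TY(Uz).
\]
These operators commute with dilations and with multiplication by radial functions. If $F(z)=\ph(v_*+z)-\ph(v_*)-z\cdot\xi$ for a fixed $\xi\in\R^N$, then \eqref{coll} gives
\begin{equation}\label{AF}
A_\alpha\ph(v_*+z,v_*)=\cA_\alpha F(z):=M_\alpha F(cz)+M_{\pi/2-\alpha}F(sz)-F(z).
\end{equation}

We shall use the following interior estimate, for $1<p<\infty$ and balls or annuli $O\Subset O'$. If its right-hand side is finite, then $F\in W^{3,p}(O)$ and
\begin{equation}\label{CZ}
\|F\|_{W^{3,p}(O)}\le C\big(\|\nabla\Delta F\|_{L^p(O')}+\|F\|_{L^\infty(O')}\big).
\end{equation}
Indeed the right-hand side controls $\Delta F$ in $W^{1,p}(O')$ by Poincar\'e's inequality, and one applies the interior $L^p$ theory of the Poisson equation \cite[Chapter 9]{GT}.

\begin{lemma}\label{lem:M}
{\rm(a)} For radial $\Psi\ge0$, the map $(z,\omega)\mapsto(Uz,-U\omega)$ preserves the measure $\Psi(z)\,dz\,d\omega$ and changes $U$ into $U^T$. In particular $M_\alpha$ and $\vec M_\alpha$ are contractions of $L^p(\Psi\,dz)$.

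{\rm(b)} For $F\in C^1$ one has $\nabla M_\alpha F=\vec M_\alpha\nabla F$ away from $0$. Hence $M_\alpha$ does not increase Lipschitz constants.

{\rm(c)} If $p>N$ and $F\in W^{3,p}_{\rm loc}$, then $M_\alpha F\in W^{3,p}_{\rm loc}$ and $\nabla\Delta M_\alpha F=\vec M_\alpha\nabla\Delta F$.
\end{lemma}

\begin{proof}
(a) The uniform measure on orthonormal pairs $(\hat z,\omega)$ is invariant under orthogonal changes of basis of their plane.

(b) The formula is clear in the direction $\hat z$. For a unit vector $e\perp z$, consider the rotations generated by $\mathcal Rx=(\hat z\cdot x)e-(e\cdot x)\hat z$. They commute with $M_\alpha$. Since $\mathcal Rz=|z|e$ and $\mathcal RUz=|z|Ze$, differentiation gives $e\cdot\nabla M_\alpha F(z)=\E\,\nabla F(Uz)\cdot Ze$.

(c) By the Funk--Hecke formula, $M_\alpha$ multiplies $|z|^{2i}P(z)$, with $P$ a homogeneous harmonic polynomial, by a number that depends only on $\alpha$ and the degree of $P$. So $M_\alpha$ preserves polynomials and commutes with $\Delta$ on them. With (b), this proves the formula for polynomials. They are dense in $W^{3,p}(B_R)$, and we conclude by (a) and \eqref{CZ}.
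\end{proof}

\subsection{Hard potentials}

Assume {\bf H2-1}. Here and in Section~\ref{sec:mom}, the positive constants $C$ and $\kappa$ depend only on $N,\gamma,b,E$. Set
\[
\vartheta(\rho)=\min\{\rho^2,\rho^{1+q}\},\qquad\Omega(v)=\jb v^\gamma\int\vartheta(s\jb v)\,d\beta .
\]
Since $\vartheta(s\jb v)\ge s^2\jb v^{1+q}$, we have $\Omega(v)\ge\kappa\jb v^{\gamma+1+q}$. The next result is proved in Section~\ref{sec:mom}.

\begin{proposition}\label{pr:mom}
A weak solution with $\int\jb v^2df_0\le E$ conserves energy, and for $0<\tau<T$,
\[
\int_0^T\!\!\int\Omega\,df_t\,dt\le C(1+T),\qquad\int_\tau^T\!\!\int\jb v^{2+\gamma+q}\,df_t\,dt<\infty .
\]
\end{proposition}

We write $\Phi=\Phi_n$ and $r=|z|$. The function $\Phi$ is radial and nondecreasing in $r$, and uniformly in $n$,
\begin{equation}\label{Phi}
\Phi\le r^\gamma,\qquad\Phi(\lambda z)\le\lambda^\gamma\Phi(z)\ \ (\lambda\ge1),\qquad|\nabla^i\Phi|\le Cr^{-i}\Phi\ \ (i\le4).
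\end{equation}
Let $E_1=4^{\gamma+1}E$. If $S\in\cP$ has $\int\jb v^2dS\le E$, if $|v|^2\ge4E_1$ and if $a_1\ge E_1a_2\ge0$, then
\begin{equation}\label{avg}
a_1\int_{|v_*|<|v|}\Phi(z)\,dS(v_*)-a_2\int_{|v_*|\le|v|}\Phi(z)\jb{v_*}^2\,dS(v_*)\ge2^{-\gamma-2}a_1\Phi(v).
\end{equation}
Indeed $\Phi(z)\ge2^{-\gamma}\Phi(v)$ on $\{|v_*|\le|v|/2\}$, a set of mass at least $1/2$, while $\Phi(z)\le2^\gamma\Phi(v)$ for $|v_*|\le|v|$.

Rescale \eqref{CZ} to $B_R\subset B_{2R}$ and let $R\to\infty$. As $p>N$, every continuous $\ph=O(\jb v^2)$ with $\nabla\Delta\ph\in L^p$ belongs to $X$ and satisfies $\|\nabla^3\ph\|_{L^p}\le C\|\nabla\Delta\ph\|_{L^p}$. By Morrey's inequality, $\nabla^2\ph$ is then H\"older continuous with exponent $q$. With \eqref{CZ} this gives, for $i=0,1,2$,
\begin{equation}\label{growth}
|\nabla^i\ph(v)|\le C\,\cK(\ph)\,\jb v^{2+q-i},\qquad\cK(\ph):=\max\Big\{\sup_{B_1}|\ph|,\ \|\nabla\Delta\ph\|_{L^p}\Big\}.
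\end{equation}

The following lemma is the heart of the proof. We write $j(x)=|x|^{p-2}x$.

\begin{lemma}\label{lem:key}
Let $F\in X$ and $m>0$ satisfy $|F(z)|\le m|z|^2$ and $\|\nabla^3F\|_{L^p}\le m$. Put $\chi=\nabla\Delta F$ and $\xi_\alpha=\nabla\Delta(\Phi\,\cA_\alpha F)$. Then $\|\xi_\alpha\|_{L^p}\le C_nm$. Moreover, for $n\ge n_0(N,\gamma,b)$,
\[
\int I_\alpha\,d\beta_n\le Cm^p,\qquad\text{where } I_\alpha=\int j(\chi)\cdot\xi_\alpha\,dz .
\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^p(\Phi\,dz)$, and let $(Y,Y')=\int Y\cdot Y'\,\Phi\,dz$. Note that $\|\chi\|\le C_nm<\infty$.

\smallskip\noindent\emph{Step 1: the quadratic part.}
We have $F(0)=0$, $\nabla F(0)=0$ and $|\nabla^2F(0)|\le2m$. Fix a smooth function $\zeta(r)$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Write
\[
F=F_0+G,\qquad F_0(z)=\tfrac12\,\zeta(r)\,z\cdot\nabla^2F(0)z,\qquad\chi_0=\nabla\Delta F_0 .
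\]
The field $\chi_0$ is supported in $\{1\le r\le2\}$, and $\|\chi_0\|+\|r\nabla\chi_0\|\le Cm$.

Decompose the quadratic form into a multiple of $r^2$ and a harmonic polynomial. On each of these two pieces $P$, the operator $M_\alpha$ acts as a number $\mu_\alpha$, equal to $1$ and to $1-\frac N{N-1}\sin^2\alpha$ respectively. Therefore $\cA_\alpha(\zeta P)=\psi(r)P$ with
\[
\psi(r)=c^2\mu_\alpha\,\zeta(cr)+s^2\mu_{\pi/2-\alpha}\,\zeta(sr)-\zeta(r),\qquad|r^i\psi^{(i)}(r)|\le Cs^2\quad(i\le3).
\]
Hence $\xi^0_\alpha=\nabla\Delta(\Phi\,\cA_\alpha F_0)$ satisfies $|\xi^0_\alpha|\le Cs^2m\,\Phi/r$. Now $r^{\gamma-1}\in L^p(B_1)$ because $q<\gamma$, and $\|r^{-1}\mathbf 1_{r>1}\|\le C$ because $p>N+\gamma$. Applying H\"older's inequality separately on $B_1$ and on its complement, we get
\begin{equation}\label{quad}
\int|\chi|^{p-1}|\xi^0_\alpha|\,dz\le Cs^2m\,\big(m^{p-1}+\|\chi\|^{p-1}\big),\qquad\|\xi^0_\alpha\|_{L^p}\le C_nm .
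\end{equation}

\smallskip\noindent\emph{Step 2: lower order terms.}
Set $\ell=\|\chi_0\|+\sum_{i\le2}\|r^{i-3}\nabla^iG\|$ and $\ell_1=\|\chi\|+m$. We claim that for every $\eps>0$,
\begin{equation}\label{lot}
\ell\le\eps\|\chi\|+C_\eps m,\qquad\|\nabla^3G\|\le C\ell_1 .
\end{equation}
On $B_1$, Morrey's inequality gives $r^{i-3}|\nabla^iG|\le Cm\,r^{q-1}=Cm\,r^{-N/p}$ for $i\le2$. Also $\nabla^3G=\nabla^3F$ there. Since $\Phi\le r^\gamma$, this ball contributes at most $Cm$ to each norm.

Next let $\lambda=1,2,4,\dots$, and recall that $|G|\le Cmr^2$. By \eqref{CZ}, interpolation and scaling,
\[
\sum_{i\le2}\int_{\lambda\le r\le2\lambda}|r^{i-3}\nabla^iG|^p\,dz\le\eps\int_{\lambda/2\le r\le4\lambda}|\chi-\chi_0|^p\,dz+C_\eps m^p\lambda^{N-p}.
\]
The same bound holds for $i=3$, with a constant in place of $\eps$. On the larger annulus, $\Phi$ is comparable to its value at $r=\lambda$, which is at most $\lambda^\gamma$. Multiply by this value and sum over $\lambda$. The series $\sum\lambda^{N+\gamma-p}$ converges, and \eqref{lot} follows.

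For $0<\lambda\le1$, the function $\Phi\,G(\lambda\,\cdot)$ belongs to $W^{3,p}_{\rm loc}(\R^N)$, because $G$ vanishes to second order at $0$ and $r^{\gamma-1}\in L^p(B_1)$. By Leibniz' rule,
\[
\nabla\Delta\big(\Phi\,G(\lambda\,\cdot)\big)=\Phi\,(\chi_\lambda+Y_\lambda),\qquad\chi_\lambda(z)=\lambda^3\chi(\lambda z),
\]
\[
Y_\lambda(z)=\sum_{i\le2}\lambda^i\,\mathsf a_i(z)\,(\nabla^iG)(\lambda z)-\lambda^3\chi_0(\lambda z).
\]
By \eqref{Phi}, the tensor coefficients satisfy $|\mathsf a_i|+r|\nabla\mathsf a_i|\le Cr^{i-3}$. Put $Y=Y_1$ and $k=3-(N+\gamma)/p$, so that $k>2$. Changing variables and using \eqref{Phi} and \eqref{lot}, we obtain
\begin{equation}\label{scal}
\|\chi_\lambda\|\le\lambda^k\|\chi\|,\quad\|Y_\lambda\|\le C\lambda^k\ell,\quad\|r\nabla Y\|\le C\ell_1,\quad\|Y_c-Y\|\le Cs^2\ell_1 .
\end{equation}
The last bound comes from $\|\partial_\lambda Y_\lambda\|\le C\ell_1$ for $\lambda\in[c,1]$. Lemma~\ref{lem:M}(c) now yields
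\begin{equation}\label{xi}
\xi_\alpha=\xi^0_\alpha+\Phi\,\big[\vec M_\alpha(\chi_c+Y_c)+\vec M_{\pi/2-\alpha}(\chi_s+Y_s)-\chi-Y\big].
\end{equation}
As $\Phi$ is bounded, this proves $\|\xi_\alpha\|_{L^p}\le C_nm$.

\smallskip\noindent\emph{Step 3: a gain at each angle.}
Since $s^2\le1/2$, we have $1-c^k-s^k\ge s^2-s^k\ge\kappa_1s^2$ with $\kappa_1=1-2^{1-k/2}>0$. Apply H\"older's inequality to \eqref{xi}, and use \eqref{quad}, \eqref{lot}, \eqref{scal} and Young's inequality. For every $\eps>0$ this gives
\begin{equation}\label{large}
I_\alpha\le(-\kappa_1s^2+\eps)\,\|\chi\|^p+C_\eps m^p .
\end{equation}

\smallskip\noindent\emph{Step 4: cancellation at small angles.}
We show that, for all $\alpha$,
\begin{equation}\label{small}
I_\alpha\le C_*s^2\big(\|\chi\|^p+m^p\big).
\end{equation}
Let $\cU V(z)=\E\,U^TV(Uz)$ for a vector field $V$. In \eqref{xi}, we drop $\xi^0_\alpha$ and the $\vec M_{\pi/2-\alpha}$ term, replace $Y_c$ by $Y$, and replace $\vec M_\alpha$ by $\cU$. By \eqref{quad}, \eqref{scal} and $|Z-U|\le s^2$, each change costs at most $Cs^2\ell_1^p$. Thus
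\[
I_\alpha\le\big(j(\chi),\cU\chi_c-\chi\big)+\big(j(\chi),(\cU-1)Y\big)+Cs^2\ell_1^p .
\]
Let $d\Sigma=\Phi(z)\,dz\,d\omega$, with $d\omega$ normalized. Consider the following functions of $(z,\omega)$:
\[
x_0=\chi(z),\qquad x_1=U^T\chi_c(Uz),\qquad y=U^TY(Uz)-Y(z).
\]
Set $\mathcal E=\int(|x_0|+|x_1|)^{p-2}|x_0-x_1|^2\,d\Sigma$. Since $p\ge2$, there is $\kappa_p>0$ such that
\[
j(x_0)\cdot(x_1-x_0)\le\tfrac1p\big(|x_1|^p-|x_0|^p\big)-\kappa_p(|x_0|+|x_1|)^{p-2}|x_0-x_1|^2 .
\]
Moreover $\int|x_1|^pd\Sigma=\|\chi_c\|^p\le\|\chi\|^p$. Therefore
\begin{equation}\label{dissip}
\big(j(\chi),\cU\chi_c-\chi\big)\le-\kappa_p\,\mathcal E .
\end{equation}

For the other term, the definition of $\cU$ and Lemma~\ref{lem:M}(a) give
\[
\big(j(\chi),(\cU-1)Y\big)=\int j(x_0)\cdot y\,d\Sigma,\qquad\big(j(\chi_c),(\cU-1)Y\big)=-\int j(x_1)\cdot y\,d\Sigma .
\]
The operator $\cU$ commutes with dilations and radial multipliers. So the change of variables $z\mapsto z/c$ shows that the second quantity equals $(j(\chi),(\cU-1)\tilde Y)$, where
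\[
\tilde Y(z)=c^{3p-3-N}\,\frac{\Phi(z/c)}{\Phi(z)}\,Y(z/c).
\]
By \eqref{Phi}, the factor in front of $Y(z/c)$ is $1+O(s^2)$. Differentiating in the dilation parameter gives $\|\tilde Y-Y\|\le Cs^2(\|Y\|+\|r\nabla Y\|)\le Cs^2\ell_1$. Averaging the two identities, we find
\[
\big(j(\chi),(\cU-1)Y\big)\le\frac12\int\big(j(x_0)-j(x_1)\big)\cdot y\,d\Sigma+Cs^2\ell_1^p .
\]
Now $|j(x_0)-j(x_1)|\le C(|x_0|+|x_1|)^{p-2}|x_0-x_1|$. By the inequalities of Young and H\"older, the last integral is at most
\[ \kappa_p\,\mathcal E+C\,\|\chi\|^{p-2}\,\|y\|^2_{L^p(\Sigma)} . \]
Differentiating $U^TY(Uz)$ in the angle and using Lemma~\ref{lem:M}(a), we get $\|y\|_{L^p(\Sigma)}\le\alpha\,(\|Y\|+\|r\nabla Y\|)\le Cs\,\ell_1$. Together with \eqref{dissip}, this proves \eqref{small}.

\smallskip\noindent\emph{Step 5: integration in $\alpha$.}
By {\bf H1}, we can choose $\alpha_0>0$ such that
\[ C_*\int_{\alpha<\alpha_0}s^2\,d\beta\le\frac{\kappa_1}2\int_{\alpha\ge\alpha_0}s^2\,d\beta . \]
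Let $n\ge1/\alpha_0$. Use \eqref{small} for $\alpha<\alpha_0$, and \eqref{large} with $\eps=\frac{\kappa_1}2\sin^2\alpha_0$ for $\alpha\ge\alpha_0$. The total coefficient of $\|\chi\|^p$ is nonpositive, and the lemma follows.
\end{proof}

We now introduce the barrier
\[ H(v)=1+|v|^2-|v|,\qquad\tfrac12\jb v^2\le H(v)\le\jb v^2 . \]
For $\eta\in(0,1]$, the norm
\[
\cN(\ph)=\max\Big\{\sup_v\frac{|\ph(v)|}{H(v)},\ \frac{\cK(\ph)}\eta\Big\}
\]
is equivalent to $\|\cdot\|_X$.

\begin{proposition}\label{pr:step}
There is $\eta=\eta(N,\gamma,E)$ with the following property. Let $S\in\cP$ satisfy $\int\jb v^2dS\le E$, and let $n\ge n_0$, $h\le h_n$ and $\cN(\ph)\le1$. Then
\[
\cN(L^n_S\ph)\le C_n,\qquad\cN(\ph+hL^n_S\ph)\le1+Ch\int\Omega\,dS+C_nh^2 .
\]
\end{proposition}

\begin{proof}
Write $L=L^n_S$, $w=\jb{v_*}$ and $\bar\Omega=\int\Omega\,dS$, so that $\bar\Omega\ge\kappa$. Put $F_x(y)=\ph(x+y)-\ph(x)-y\cdot\nabla\ph(x)$.

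\smallskip\noindent\emph{Step 1: third derivatives.}
We have $|F_{v_*}(z)|\le Cw^q|z|^2$. For $|z|\le w$ this follows from \eqref{growth} and Taylor's formula. For $|z|\ge w$ it follows from $|\ph|\le H$ and $|\nabla\ph(v_*)|\le Cw^{1+q}$. So Lemma~\ref{lem:key} applies to $F_{v_*}$ with $m=Cw^q$. Integrating in $v_*$ and using \eqref{AF} and \eqref{pq}, we get
\[
\|\nabla\Delta L\ph\|_{L^p}\le C_n,\qquad\int j(\nabla\Delta\ph)\cdot\nabla\Delta L\ph\,dv\le C\int w^{pq}\,dS\le C\bar\Omega .
\]
Clearly $|L\ph|\le C_n\jb v^2$, so $\cN(L\ph)\le C_n$. A second order expansion in $h$ gives
\begin{equation}\label{step1}
\|\nabla\Delta(\ph+hL\ph)\|_{L^p}^p\le\eta^p+Ch\bar\Omega+C_nh^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: collisions with faster particles.}
Let
\[ L^{\le}\ph(v)=\iint_{|v_*|\le|v|}\Phi(z)\,A_\alpha\ph(v,v_*)\,d\beta_n\,dS(v_*). \]
We claim that
\begin{equation}\label{fast}
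|L\ph(v)-L^\le\ph(v)|\le C\jb v^2\,\bar\Omega .
\end{equation}
By \eqref{tay} and \eqref{growth},
\begin{equation}\label{crude}
|A_\alpha\ph(v,v_*)|\le Cs^2(\jb v+w)^{2+q}.
\end{equation}
For $|v_*|\le|v|$, the subtracted term in $L\ph$ is thus at most $Cs^2\jb v^2w^{\gamma+q}$, which is compatible with \eqref{fast}.

Now let $|v_*|>|v|$. Then $|\Phi(z)-\Phi(v_*)|\le C\jb v\,w^{\gamma-1}$. This follows from the mean value theorem if $w\ge4\jb v$, and is trivial otherwise. Multiplied by \eqref{crude}, this difference gives $Cs^2\jb v\,w^{\gamma+1+q}$, which is again compatible with \eqref{fast}. It remains to show that
\begin{equation}\label{Adiff}
|A_\alpha\ph(v,v_*)-A_\alpha\ph(0,v_*)|\le C\jb v^2\,\vartheta(sw).
\end{equation}
With $\omega\perp y$, set
\[
\Gamma(x,y)=\E\,\ph(x+s^2y+sc|y|\omega)-\ph(x)=s^2y\cdot\nabla\ph(x)+M_{\pi/2-\alpha}F_x(sy).
\]
Then $A_\alpha\ph(v,v_*)=\Gamma(v_*,z)+\Gamma(v,-z)$. By \eqref{growth} and Lemma~\ref{lem:M}(b),
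\begin{align}
|\Gamma(x,y)|&\le C\eta\,s^2|y|\,\big[\jb x^{1+q}+|y|(\jb x+s|y|)^q\big],\label{G1}\\
|\nabla_y\Gamma(x,y)|&\le Cs^2(\jb x+|y|)^{1+q},\label{G2}\\
|\nabla_x\Gamma(x,y)|&\le Cs|y|\,(\jb x+s|y|)^q,\label{G3}
\end{align}
with $C$ independent of $\eta$. By \eqref{G2}, the left-hand side of \eqref{Adiff} is at most
\[ C|v|\,s^2w^{1+q}+|\Gamma(v,v_*)-\Gamma(0,v_*)| . \]
The last term is at most $C\jb v^{1+q}\vartheta(sw)$, by \eqref{G1} if $sw\le1$ and by \eqref{G3} if $sw\ge1$. This proves \eqref{Adiff} and \eqref{fast}.

\smallskip\noindent\emph{Step 3: collisions with slower particles.}
Let $|v|^2\ge4E_1$, $|v_*|\le|v|$ and $\rho=s|v|$. Since $\ph\le H$,
\[
A_\alpha\ph\le H(v)-\ph(v)+I,\qquad I:=\E H(v')-H(v)+\E\ph(v'_*)-\ph(v_*).
\]
From \eqref{coll} and Jensen's inequality,
\[
\E|v'|^2=c^2|v|^2+s^2|v_*|^2,\qquad\E|v'|\ge c^2|v|-s^2|v_*|,\qquad|v'_*|\ge\rho-2|v_*| .
\]
If $\rho\ge12E_1$, we use $|\ph|\le H$ and the conservation of energy:
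\[
I\le2w^2-|v_*|+|v|-\E|v'|-\E|v'_*|\le-(1-s)\rho+3w^2\le-\frac\rho4+3w^2 .
\]
If $\rho\le12E_1$, then \eqref{G1} gives $\E\ph(v'_*)-\ph(v_*)=\Gamma(v_*,z)\le C_1\eta\,\rho^2w^2$, with $C_1=C_1(N,\gamma,E)\ge1$. As $|v|\ge4$,
\[
I\le s^2\big(-|v|^2+|v_*|^2+2|v|\big)+C_1\eta\,\rho^2w^2\le-\frac{\rho^2}2+\rho^2\big(|v|^{-2}+C_1\eta\big)w^2 .
\]
Choose $\eta=1/(4C_1E_1)$. In both cases, \eqref{avg} then shows that $\int_{|v_*|\le|v|}\Phi(z)\,I\,dS\le0$. Hence
\[
L^\le\ph(v)\le\lambda(v)\,\big(H(v)-\ph(v)\big),\qquad\lambda(v)=\iint_{|v_*|\le|v|}\Phi(z)\,d\beta_n\,dS\le C_n .
\]
If $hC_n\le1$, it follows that $\ph+hL^\le\ph\le H$ at $v$. The same argument applies to $-\ph$.

\smallskip\noindent\emph{Step 4: conclusion.}
For $|v|^2\le4E_1$, \eqref{crude} gives $|L^\le\ph|\le C$. Combining this with Step~3 and \eqref{fast}, we obtain
\[
|\ph+hL\ph|\le(1+Ch\bar\Omega)\,H\ \text{ on }\R^N,\qquad|\ph+hL\ph|\le\eta+Ch\bar\Omega\ \text{ on }B_1 .
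\]
With \eqref{step1}, this is the desired bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stab}]
By Proposition~\ref{pr:mom}, $f$ and $g$ conserve energy. They are therefore continuous on $[0,\infty)$ with values in $\cP$, and $t\mapsto D_t$ is continuous for $\cN^*$.

Let $\cN(\ph)\le1$. By \eqref{growth}, the functions $\ph(v)\zeta(|v|/R)$, $R\ge1$, have Hessians bounded by $C\jb v^q$. The second bound of Proposition~\ref{pr:mom} and dominated convergence extend \eqref{diff} to $\ph$ at positive times. By \eqref{crude}, condition \eqref{ita} holds with
\[
e_n(u)=C\iint(\jb v+\jb{v_*})^{2+q}\Big(|z|^\gamma\!\int s^2d\beta-\Phi_n(z)\!\int s^2d\beta_n\Big)\,dS_u\,dS_u ,
\]
and $\int_\tau^Te_n\to0$ for the same reason. Proposition~\ref{pr:step} gives \eqref{itb} with $\Lambda(u)=C\int\Omega\,dS_u$. Lemma~\ref{lem:iter} and the first bound of Proposition~\ref{pr:mom} yield
\[ \cN^*(D_T)\le e^{C(1+T)}\,\cN^*(D_\tau). \]
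Let $\tau\to0$ and use the equivalence of the norms.
\end{proof}

\subsection{Moderately soft potentials}

\begin{proof}[Proof of \eqref{W1}]
Under {\bf H2-2} we have $\int s\,d\beta<\infty$ and $-1<\gamma\le0$. By \eqref{tay} and approximation, \eqref{weak} holds for all Lipschitz $\ph$, including for $\tau=0$. It also holds for $\ph=|v|^2$. So momentum and energy are conserved, and $t\mapsto f_t$ is continuous in $\cP$.

We apply Lemma~\ref{lem:iter} with $\cN$ the Lipschitz seminorm. Let $|\nabla\ph|\le1$. We use \eqref{AF} with $\xi=0$, Lemma~\ref{lem:M}(b), \eqref{tay} and $|\nabla\Phi_n|\le\Phi_n/|z|$. They give, almost everywhere,
\[
\big|\nabla_v(\Phi_nA_\alpha\ph)+\Phi_n\nabla\ph(v)\big|\le(c+s+2s)\,\Phi_n\le(1+3s)\,\Phi_n .
\]
Hence $\cN(L^n_S\ph)\le C_n$. If moreover $h\,\|\Phi_n\|_{L^\infty}\int d\beta_n\le1$, then
\[ \cN(\ph+hL^n_S\ph)\le1+3h\,J(S)\int s\,d\beta . \]
As $J$ is convex, \eqref{itb} holds with $\Lambda(u)=3J(S_u)\int s\,d\beta$. Finally \eqref{ita} holds with
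\[
e_n(u)=4\iint|z|\Big(|z|^\gamma\!\int s\,d\beta-\Phi_n(z)\!\int s\,d\beta_n\Big)\,dS_u\,dS_u ,
\]
whose time integral tends to $0$ by dominated convergence. We conclude by letting $\tau\to0$.
\end{proof}

\section{Proof of the estimates on tails and concentration}\label{sec:apriori}

\subsection{Hard potentials}\label{sec:mom}

For $R\ge1$, set
\[
k_R(v)=R^2\big(1-e^{-|v|^2/R^2}\big),\qquad\psi_R(v)=|v|^2-k_R(v).
\]
Then $0\le\psi_R\le\min\{|v|^2,|v|^4/R^2\}$. We start with a truncated Povzner inequality.

\begin{lemma}\label{lem:pov}
There are absolute constants $\kappa_0,C_0>0$ such that, for $|v_*|\le|v|$,
\[
A_\alpha k_R\ge\min\Big\{1,\frac{s^2|v|^2}{R^2}\Big\}\,\Big(\kappa_0\min\{R^2,|v|^2\}-C_0|v_*|^2\Big).
\]
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. Put $x=|v|^2$, $x_*=|v_*|^2$ and $\delta=x-x_*$. By \eqref{coll},
\[ |v'|^2=x-s^2\delta+y,\qquad|v'_*|^2=x_*+s^2\delta-y,\qquad y=2sc\,|z|\,\omega\cdot v . \]
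The quantity $y$ is odd in $\omega$, and $|y|\le2sc\,|z\wedge v|\le2sc\,|v||v_*|$. Therefore
\[
A_\alpha k_1=e^{-x_*}(1-e^{-s^2\delta})(1-e^{-c^2\delta})-\big(e^{-x+s^2\delta}+e^{-x_*-s^2\delta}\big)\,\E(\cosh y-1).
\]
The first term is nonnegative. If $x_*\le\frac12\min\{1,x\}$, it is at least $\kappa_0\min\{1,s^2x\}\min\{1,x\}$. So in all cases it is at least $\kappa_0\min\{1,s^2x\}(\min\{1,x\}-2x_*)$.

For the second term, note that $x-s^2\delta\ge x_*+s^2\delta$ and $\cosh y-1\le\min\{1,y^2/2\}\,e^{|y|}$. Its absolute value is thus at most
\[ \min\{2,4s^2xx_*\}\,e^{-(s|v|-c|v_*|)^2}. \]
Considering $x_*\ge1$ and $x_*\le1$ separately, we bound this by $Cx_*\min\{1,s^2x\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:mom}]
By condition (ii) and dominated convergence, \eqref{weak} holds for $\ph=k_R$. By symmetry, its right-hand side is an integral over $|v_*|\le|v|$, with weight $1$ on $|v_*|<|v|$ and weight $1/2$ on $|v_*|=|v|$.

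Let $R_0^2=\max\{4E_1,E_1C_0/\kappa_0\}$ and $R\ge R_0$. We use Lemma~\ref{lem:pov} and \eqref{avg}, which also holds for $\Phi=|z|^\gamma$. After integration in $v_*$, each $v$ with $|v|\ge R_0$ gives a nonnegative contribution. The velocities $|v|\le R_0$ contribute at least $-C/R^2$. Hence
\begin{equation}\label{kR}
\int k_R\,df_t\ge\int k_R\,df_\tau+\kappa\int_\tau^t\mathcal D_R(u)\,du-\frac{C(t-\tau)}{R^2},
\end{equation}
where
\[
\mathcal D_R(u)=\int_{|v|\ge R}|v|^\gamma\int\min\{R^2,s^2|v|^2\}\,d\beta\,df_u(v).
\]
By narrow continuity, \eqref{kR} extends to $\tau=0$. Letting $R\to\infty$ shows that the energy at time $t$ is at least the initial one. By (i) it is therefore constant. Subtracting \eqref{kR} from the energy, we get for $0\le\tau\le t$
\begin{equation}\label{tail}
\kappa\int_\tau^t\mathcal D_R(u)\,du\le\int\psi_R\,df_\tau+\frac{C(t-\tau)}{R^2}.
\end{equation}

In particular $\int_0^T\mathcal D_R\le C(1+T)$ for all $R\ge R_0$. We integrate this against $R^{q-2}dR$ on $[R_0,\infty)$, a finite measure since $q<1$. Let $|v|\ge2R_0$, $\rho=s|v|$ and $R'=\max\{R_0,\rho/2\}$. Then $2R'\le|v|$ and
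\[
\int_{R'}^{2R'}\min\{R^2,\rho^2\}\,R^{q-2}\,dR\ge\kappa\,\rho^2(R')^{q-1}\ge\kappa\,\vartheta(\rho).
\]
As $\Omega$ is bounded on $B_{2R_0}$, this proves the first estimate.

For the second, note that $\mathcal D_R(u)\ge\kappa R^{2+\gamma}f_u(\{|v|\ge R\})$. Fix $q'$ with $q<q'<\min\{\gamma,1\}$. By \eqref{tail} with $\tau=0$, the moment of order $2+q'$ is integrable in time. It is thus finite at some arbitrarily small times $\tau$. For such $\tau$, we use \eqref{tail} again, now with $\psi_R\le R^{-q'}|v|^{2+q'}$:
\[
\int_\tau^Tf_u(\{|v|\ge R\})\,du\le C_{f,\tau,T}\,R^{-2-\gamma-q'} .
\]
Since $q'>q$, the second estimate follows.
\end{proof}

\subsection{Moderately soft potentials}

\begin{proof}[Proof of \eqref{Jbound}]
The case $\gamma=0$ is trivial, so let $a=-\gamma\in(0,\nu)$. By {\bf H2-2}, the density of $\beta$ is at most $C\alpha^{-1-\nu}$, and at least $\kappa\,\alpha^{-1-\nu}$ on some interval $(0,\alpha_1]$.

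The variance of $f_t$ is constant and positive, so no $f_t$ is a Dirac mass. By compactness of $\{f_t\}_{t\le T}$, there is $r_0>0$ such that
\begin{equation}\label{nonconc}
f_t(\{|v-w|\ge r_0\})\ge r_0\qquad\text{for all }t\le T,\ w\in\R^N .
\end{equation}
Below, constants may depend on $r_0$ but not on $\eps\in(0,r_0]$. Set
\[ K(x)=(\eps+|x|)^{-a},\qquad u(t,w)=\int K(v-w)\,df_t(v). \]
The function $u$ is continuous and bounded, and tends to $0$ as $|w|\to\infty$, uniformly in $t\le T$. As $K$ is Lipschitz, $u$ is $C^1$ in $t$, and by symmetry
\[
\partial_tu(t,w)=\iint|z|^{-a}\int\delta_\alpha\,d\beta\;df_t\,df_t,\qquad\delta_\alpha=\E K(v'-w)-K(v-w).
\]
Fix $t$, and let $w$ be a point where $u(t,\cdot)$ attains its maximum $m$. Put $y=w-v_*$, $x_\eps=\eps+|v-w|$ and $y_\eps=\eps+|y|$.

\smallskip\noindent\emph{Step 1: freezing the coefficient.}
We claim that
\begin{equation}\label{delta}
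\int|\delta_\alpha|\,d\beta\le C\,|z|\,x_\eps^{-1-a}.
\end{equation}
Let $\rho=s|z|=|v'-v|$. If $\rho\le x_\eps/2$, the mean value theorem gives $|\delta_\alpha|\le C\rho\,x_\eps^{-1-a}$. If $\rho\ge2x_\eps$, then $|\delta_\alpha|\le x_\eps^{-a}\le\rho\,x_\eps^{-1-a}$. Both ranges are handled by $\int s\,d\beta<\infty$.

In the remaining range, $|\delta_\alpha|\le x_\eps^{-a}+\big|\rho-|v-w|\big|^{-a}$ and $d\beta\le C|z|^\nu\rho^{-1-\nu}d\rho$. As $a<1$, this range contributes at most $C(|z|/x_\eps)^\nu x_\eps^{-a}$. It is empty unless $|z|\ge x_\eps/2$, and $\nu<1$, so \eqref{delta} follows.

For $\lambda\ge0$, the number $\lambda^{1-a}$ lies between $1$ and $\lambda$. Taking $\lambda=|z|/y_\eps$, we get
\[
|z|\,\big||z|^{-a}-K(y)\big|\le y_\eps^{-a}\,\big||z|-y_\eps\big|\le y_\eps^{-a}\,x_\eps .
\]
With \eqref{delta}, replacing $|z|^{-a}$ by $K(y)$ in $\partial_tu$ therefore costs at most
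\[ C\iint K(v-w)\,K(v_*-w)\,df_t\,df_t=Cm^2 . \]

\smallskip\noindent\emph{Step 2: moving the collision onto $w$.}
We have $v'-w=c\,Uz-y$. The function $K$ is radial, so the reflection that exchanges the directions of $z$ and $y$ gives
\begin{align*}
\E_{\omega\perp z}K(c\,Uz-y)&=\E_{\omega\perp y}K(cz-Uy)\\
&\le c^{-a}\,\E_{\omega\perp y}K\big(v-w-|y|\tan\alpha\;\omega\big).
\end{align*}
Integrating in $v$ and using $u\le m$, we find
\[
\int\delta_\alpha\,df_t(v)\le(c^{-a}-1)\,m-\Delta_\alpha,\qquad\Delta_\alpha:=m-\E_{\omega\perp y}\,u\big(t,w+|y|\tan\alpha\;\omega\big)\ge0 .
\]
Since $\int(c^{-a}-1)\,d\beta<\infty$, it follows that
\begin{equation}\label{maxpt}
\partial_tu(t,w)\le Cm^2-\int K(y)\int\Delta_\alpha\,d\beta\;df_t(v_*).
\end{equation}

\smallskip\noindent\emph{Step 3: the dissipation.}
For any unit vector $\omega$ and any $l>0$,
\[
\frac1l\int_l^{2l}u(t,w+\rho\omega)\,d\rho\le\sup_{\rho_0\in\R}\,\frac1l\int_l^{2l}|\rho-\rho_0|^{-a}\,d\rho\le C_2\,l^{-a}.
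\]
Choose $l$ so that $C_2l^{-a}=m/2$. For $m$ large enough, $2l\le r_0\tan\alpha_1$. Let $|y|\ge r_0$. In the variable $\rho=|y|\tan\alpha$, we then have $d\beta\ge\kappa|y|^\nu l^{-1-\nu}d\rho$ on $[l,2l]$. Hence
\[ \int\Delta_\alpha\,d\beta\ge\kappa\,|y|^\nu\,l^{-\nu}\,m\ge\kappa\,|y|^\nu\,m^{1+\nu/a}. \]
Moreover $K(y)|y|^\nu\ge2^{-a}r_0^{\nu-a}$. We insert this in \eqref{maxpt} and use \eqref{nonconc} and $1+\nu/a>2$. This gives $m_0,\kappa_2>0$ such that
\[
m\ge m_0\quad\Longrightarrow\quad\partial_tu(t,w)\le-\kappa_2\,m^{1+\nu/a}.
\]

Let $\bar u(t)=m_0+(\kappa_2t)^{-a/\nu}$. For small $t$ we have $u<\bar u$, since $u\le\eps^{-a}$. At a first contact point we would have
\[ \partial_tu\ge\bar u'\ge-\frac a\nu\,\kappa_2\,\bar u^{1+\nu/a}, \]
which is impossible because $a<\nu$. So $u\le\bar u$ on $(0,T]\times\R^N$. Letting $\eps\to0$ gives \eqref{Jbound}.
\end{proof}

\subsection{The Cauchy problem}

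\begin{proof}[Proof of Theorem~\ref{th:cauchy}]
\emph{Uniqueness.} Under {\bf H2-1}, this is Theorem~\ref{th:stab}. Under {\bf H2-2}, it follows from Proposition~\ref{pr:soft}, because $|\gamma|/\nu<1$. If $f_0$ is a Dirac mass, the conservation of momentum and energy forces $f_t=f_0$.

\smallskip\noindent\emph{Existence.} For the bounded kernel $(\Phi_n,\beta_n)$, the equation is an ordinary differential equation in the space of finite measures. Wild's expansion gives a global solution $f^n$ starting from $f_0$, with values in $\cP$, which conserves momentum and energy.

Fix $\ph\in C_c^2$ and set $\mathcal Q_n=\Phi_n(z)\int A_\alpha\ph\,d\beta_n$. By \eqref{tay}, these continuous functions converge locally uniformly to $|z|^\gamma\int A_\alpha\ph\,d\beta$. We claim that
\begin{equation}\label{UI}
\lim_{R\to\infty}\ \sup_n\int_0^T\!\!\iint_{\max\{|v|,|v_*|\}\ge R}|\mathcal Q_n|\,df^n_t\,df^n_t\,dt=0 .
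\end{equation}
Under {\bf H2-2}, this follows from $|\mathcal Q_n|\le C|z|^{1+\gamma}$ and the energy bound.

Under {\bf H2-1}, let $\Theta_n$ be defined as $\Theta$, with $\beta_n$ in place of $\beta$. For $|v_*|\le|v|$ we have $|\mathcal Q_n|\le C\,\Phi_n(v)\Theta_n(|v|)$. The proof of \eqref{tail} applies to $f^n$, with $(\Phi_n,\beta_n)$ in $\mathcal D_R$ and the same constants. It gives
\begin{equation}\label{UI2}
\int_0^T\!\!\int_{|v|\ge R}\Phi_n(v)\,\Theta_n(|v|)\,df^n_t\,dt\le C\int\psi_R\,df_0+\frac{CT}{R^2}.
\end{equation}
The right-hand side tends to $0$ as $R\to\infty$, which proves \eqref{UI}.

By \eqref{UI}, the maps $t\mapsto\int\ph\,df^n_t$ are equicontinuous. The measures $f^n_t$ are tight. So a subsequence converges narrowly, locally uniformly in time, to a narrowly continuous $f$. This limit satisfies (i) by Fatou's lemma, and conserves momentum. In the hard case it satisfies (ii) with $\tau=0$, by \eqref{UI2} and the monotonicity of $\Phi_n\Theta_n$ in $n$. Finally \eqref{UI} lets us pass to the limit in the weak formulation, including for $\tau=0$. Conservation of energy was proved above for all weak solutions.

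\smallskip\noindent\emph{Continuity.} Under {\bf H2-1}, this follows from Theorem~\ref{th:stab}. Under {\bf H2-2}, let $f^k_0\to f_0$ in $\cP$. The compactness argument just given applies to the corresponding solutions $f^k$, and every limit point is a weak solution starting from $f_0$. By uniqueness, $f^k_t\to f_t$ narrowly. The energies are conserved, so they converge as well.
\end{proof}

\end{document}
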